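# An h-principle for closed quaternionic 4-forms in dimension eight

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $Sp(2)Sp(1)$-structure on a closed 8-manifold is homotopic to a smooth one whose fundamental 4-form is closed and represents any prescribed cohomology class of positive square. We also determine the weak homotopy type of the space of these structures. The proof combines convex integration, Nash iteration and an elliptic correction. Its main algebraic step is the computation of the discriminant of a pencil of binary cubics.

## 1. Introduction

Let $\omega_1,\omega_2,\omega_3$ be the standard Kähler forms on $\mathbb H^2$, and put $\Omega_*=\frac12\sum\omega_a^2$. The stabilizer of $\Omega_*$ in $GL(8,\mathbb R)$ is $Sp(2)Sp(1)$. A 4-form $\Omega$ on an oriented 8-manifold is *quaternionic* if at each point it equals $\Omega_*$ in some oriented frame. Such a form is the same as an almost quaternion-Hermitian structure, and it determines a metric. If $\Omega$ is parallel, the metric is quaternion-Kähler and hence Einstein. If $\Omega$ is closed, the structure is called *harmonic*. This is the quaternionic counterpart of an almost Kähler structure.

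### Previous results

The parallel case is very rigid. Compact examples of positive scalar curvature are symmetric, by Poon and Salamon [PS]; the recent preprints [O, HLW] give the same conclusion in all dimensions. Hristova and Minchev [HM] studied the further reduction to an irreducible $SO(4)$ defined by a *cubic discriminant*. They showed that the non-flat torsion-free examples are locally $G_2/SO(4)$ or its noncompact dual.

Swann [Sw] proved that in dimensions $4n\ge12$ a closed fundamental form is parallel. For closed non-parallel forms in dimension eight, the following was known.

* Bryant showed that local examples are abundant (see [CMS, §1]).
* Salamon [S2] found the first compact example, a nilmanifold. Giovannini and Conti–Madsen found more (see [CM]).
* Conti, Madsen and Salamon [CMS] found examples on $G_2/SO(4)$. To my knowledge, this was the only simply connected closed manifold known to carry one.
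* Fowdar [F] proved that a compact example cannot be Einstein with nonnegative scalar curvature.

No general existence theorem was available. Conti and Madsen remarked that these structures "appear to be fairly rigid objects". The equation $d\Omega=0$ imposes 56 conditions on 51 unknown functions. The h-principles for closed stable forms [CN, M] do not apply, because the orbit of $\Omega_*$ has codimension 19.

### Results

Throughout, $M$ is a closed connected oriented 8-manifold. Let $\mathcal Q$ be the space of smooth quaternionic forms on $M$, and let $\mathcal Q_{\rm cl}$ be the subspace of closed ones, both with the $C^\infty$ topology. Since $\Omega^2$ is a positive volume form, the class of any $\Omega\in\mathcal Q_{\rm cl}$ lies in
$$\mathcal P=\{a\in H^4(M;\mathbb R): a^2[M]>0\}.$$
We show that there is no other obstruction.

**Theorem.**

1. *For every $\Omega\in\mathcal Q$ and every $a\in\mathcal P$, there is a smooth closed quaternionic form that represents $a$ and is homotopic to $\Omega$ in $\mathcal Q$. It can be chosen so that its metric is not Einstein, and in particular so that it is not parallel.*
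2. *The map $\mathcal Q_{\rm cl}\to\mathcal Q\times\mathcal P$, $\Omega\mapsto(\Omega,[\Omega])$, is a weak homotopy equivalence.*

**Corollary.**

* (a) *$M$ admits a non-parallel harmonic $Sp(2)Sp(1)$-structure inducing its orientation if and only if $\mathcal Q\neq\emptyset$ and $b_4^+(M)>0$.*
* (b) *Such structures exist on $\mathbb HP^2$, on $Gr_2(\mathbb C^4)$, and on infinitely many closed 2-connected 8-manifolds.*
* (c) *Every finitely presented group is the fundamental group of a closed 8-manifold with such a structure.*
* (d) *If $b_4^+(M)>0$, every irreducible $SO(4)$-structure in the sense of [HM] that induces the orientation is homotopic to one with closed fundamental form.*

The proof has three parts. Section 3 constructs closed forms that are uniformly close to quaternionic ones. Section 4 shows that an error which is small in a Hölder norm can be removed. Section 5 passes from a small uniform error to a small Hölder error, using Nash's iteration [N] with mollification as in [CDS].

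**Conventions.** $D$ denotes a closed ball of parameters $p$, possibly a point, in which case $\partial D=\emptyset$. Families are continuous in $p$ with values in smooth sections. We never differentiate in $p$, and usually omit it from the notation.

## 2. Algebra

Let $V=\mathbb R^8$, with oriented orthonormal coframe $e^0,\dots,e^3,f^0,\dots,f^3$. For cyclic permutations $(a,b,c)$ of $(1,2,3)$, put $\sigma_a=e^{0a}+e^{bc}$ and $\sigma'_a=f^{0a}+f^{bc}$. Then $\omega_a=\sigma_a+\sigma_a'$ and
$$\Omega_*=3e^{0123}+3f^{0123}+\sum_a\sigma_a\wedge\sigma'_a.$$
The group $G=GL^+(V^*)$ acts on forms by substitution. Write $K=Sp(2)Sp(1)$ and $\mathcal O=G\Omega_*$, an embedded submanifold of $\Lambda^4V^*$.

Let $H=\ker e^0$. We identify forms on $H$ with forms not involving $e^0$. Put
$$\beta=\Omega_*|_H,\qquad \mathcal A=\beta+e^0\wedge\Lambda^3H^*,\qquad \mathcal A^+=\{\phi\in\mathcal A:\phi^2>0\}.$$
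Let $P\subset G$ be the stabilizer of the ray $\mathbb R_+e^0$. It acts on $H^*=V^*/\mathbb Re^0$. Since $K$ is transitive on the unit sphere, $\mathcal O=P\Omega_*$.

We use two standard facts.

**(F1)** ([S1, Sw].) The normal space to $\mathcal O$ at $\Omega_*$ is the sum of two irreducible $K$-modules $N_5$ and $N_{14}$. The first consists of the trace-free quadratic expressions in the $\omega_a$. The second consists of the $Sp(1)$-invariant self-dual forms orthogonal to $\Omega_*$. The map $S\mapsto S\Omega_*$ is an isomorphism from trace-free symmetric endomorphisms to anti-self-dual 4-forms.

**(F2)** ([CM, Lemma 2.1].) The orbit $\mathcal S=GL^+(H^*)\beta$ is open in $\Lambda^4H^*$, and the identity component of the stabilizer of $\beta$ is the split group $G_2^*$. Thus $\Lambda^3H^*=\Lambda_1\oplus\Lambda_7\oplus\Lambda_{27}$, with irreducible summands. Here $\Lambda_7=\{v\lrcorner\beta:v\in H\}$, and $\Lambda_7\oplus\Lambda_{27}$ is the kernel of $\alpha\mapsto\alpha\wedge\beta$. The map $\wedge\beta:\Lambda^2H^*\to\Lambda^6H^*$ is onto.

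The first lemma gives the h-principle for closed split $G_2$ 4-forms, which is due to Mayther [M]. We will repeat that construction with an additional integral constraint.

**Lemma 1.** *For $b\in\mathcal S$ and $0\ne\zeta\in H^*$, the component of $b$ in $\mathcal S\cap(b+\zeta\wedge\Lambda^3H^*)$ has convex hull $b+\zeta\wedge\Lambda^3H^*$.*

*Proof.* Write $b=b_0+\zeta\wedge\nu$, with $b_0$ and $\nu$ forms on $\mathbb R^6$. The form $b_0$ is Hodge dual to a 2-form, so it is fixed by a maximal torus of $SO(6)$. This torus contains $-1$, which sends $\nu$ to $-\nu$. Rescaling $\zeta$ rescales $\nu$. Viewed in $\Lambda^3(\mathbb R^6)^*$, the convex hull is therefore an open cone containing zero. ∎

### A pencil of cubics

For a binary cubic $T$ in variables $e,f$, define a 3-form $[T]$, linear in $T$, by
$$[(se+tf)^3]=(se^1+tf^1)\wedge(se^2+tf^2)\wedge(se^3+tf^3).$$
With $\varpi=\sum_{a=0}^3e^a\wedge f^a$, expansion gives
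$$\Omega_*=e^0\wedge[3e^3+3ef^2]+f^0\wedge[3f^3+3e^2f]-\tfrac12\varpi^2.$$
Set $x=\sqrt3f+e$ and $y=\sqrt3f-e$, and define $x^a,y^a$ in the same way. Put
$$U=x^3+y^3,\qquad W_k=x^3-kx^2y+kxy^2-y^3,$$
and
$$\phi_s=\tfrac12e^0\wedge[W_{2\exp(24s)}]+\tfrac1{2\sqrt3}f^0\wedge[U]-\tfrac12\varpi^2.\tag{1}$$
Then $\phi_s\in\mathcal A$ and $\phi_0=\Omega_*$.

For $a=1,2,3$, let $X_a\in\operatorname{End}V^*$ annihilate $e^0$ and $f^0$ and satisfy
$$X_ax^a=2x^a,\qquad X_ay^a=-2y^a,\qquad X_ax^b=-x^b,\qquad X_ay^b=y^b$$
for $b\in\{1,2,3\}\setminus\{a\}$. The $X_a$ commute. Acting as derivations, they annihilate $[x^3]$, $[y^3]$ and $\varpi$. Hence they lie in $\mathfrak g_2^*$, and their exponentials preserve $\mathcal A$.

The operator $L=X_1^2+X_2^2+X_3^2$ on forms multiplies $[x^2y]$ and $[xy^2]$ by $16+4+4=24$. Therefore
$$\phi_s=\exp(sL)\Omega_*.\tag{2}$$

Let $s_0=\frac1{24}\log3$. Let $\mathcal Y$ be the set of points joined to $(1,0)$ by a smooth path in
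$$\{(g,s)\in G\times[0,s_0]:g\phi_s\in\mathcal A\}.$$

**Lemma 2.** *The convex hull of $\{g\phi_s:(g,s)\in\mathcal Y\}$ contains $\mathcal A^+$.*

*Proof.* First move from $(1,0)$ to $(1,s_0)$, where the cubic in (1) is $W=W_6$. The shear $e^0\mapsto e^0+rf^0/\sqrt3$ preserves $\varpi$ and replaces $U$ in (1) by
$$U+rW=(1+r)x^3-6rx^2y+6rxy^2+(1-r)y^3.$$
The discriminant of this cubic is
$$-27(1+22r^2-7r^4),$$
which is negative for $0\le r\le1$.

A real cubic of negative discriminant is a sum of the cubes of two independent real linear forms, uniquely up to order. So there are unique $A_r\in SL(2,\mathbb R)$ and $c_r>0$ with $A_r(U+rW)=c_rU$. They depend smoothly on $r$, with $A_0=1$ and $c_0=1$.

After the shear, apply $A_r$ to the three pairs $(x^a,y^a)$, and substitute $e^0\mapsto c_re^0$, $f^0\mapsto c_r^{-1}f^0$. We obtain
$$\tfrac{c_r}2e^0\wedge[A_rW]+\tfrac1{2\sqrt3}f^0\wedge[U]-\tfrac12\varpi^2\in\mathcal A.$$
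This defines a path in $\mathcal Y$. At its end, $U+W=2(x-y)^3+2y^3$. Thus $A_1$ is the substitution $x\mapsto x+y$, $y\mapsto y$, and
$$A_1W=x^3-3x^2y-3xy^2.\tag{3}$$
The coefficient of $xy^2$, which is positive in $W_2$, has become negative.

Let $\mathcal C\subset\Lambda^3H^*$ be the closed convex hull of the forms $\alpha$ with $\beta+e^0\wedge\alpha=g\phi_s$ for some $(g,s)\in\mathcal Y$. The identity component of the stabilizer of $\beta$ in $P$ acts on $\mathcal Y$. Hence $\mathcal C$ is invariant under $G_2^*$, under positive scaling, and under translation by $\Lambda_7$.

Apply $\exp(-4t)\exp(tX_1)$ to the forms $\alpha$ at the two ends of our path, and let $t\to\infty$. Only the monomial $\delta=x^1\wedge y^2\wedge y^3$ survives. By (3), both $\delta$ and $-\delta$ lie in $\mathcal C$.

The $G_2^*$-module $\mathcal C\cap(-\mathcal C)$ therefore contains $\Lambda_7$ and $\delta$. The $X_1$-weight of $\delta$ is 4, whereas all weights in $\Lambda_1\oplus\Lambda_7$ are at most 2. So this module also contains $\Lambda_{27}$. Since $\Omega_*^2>0$, it follows that $\beta+e^0\wedge\mathcal C$ contains $\mathcal A^+$. Finally, a convex set contains the interior of its closure. ∎

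### Small oscillations

**Lemma 3.** *There are unit covectors $\xi_1,\dots,\xi_m$, a compact neighbourhood $\mathcal V$ of $\Omega_*$ in $\mathcal O$, and smooth maps*
$$Y_j:\mathcal V\to\operatorname{End}V^*,\qquad A_j:\mathcal V\times\{E\in\Lambda^4V^*:|E|\le2\}\to\mathbb R$$
*with the following properties, where $Y_j=Y_j(\Omega)$.*

* (a) *$Y_j$ is conjugate to $X_1$, and $Y_j\xi_j=0$.*
* (b) *$\exp(rY_j)\Omega-\Omega\in\xi_j\wedge\Lambda^3V^*$ for all $r\in\mathbb R$.*
* (c) *$E-\sum_jA_j(\Omega,E)^2\,Y_j^2\Omega\in T_\Omega\mathcal O$.*

*Here $Y_j^2\Omega$ means $Y_j(Y_j\Omega)$.*

*Proof.* We have $[xy^2]-[x^2y]=m_1+m_2+m_3$, where
$$m_a=\tfrac13(x^a\wedge y^b\wedge y^c-y^a\wedge x^b\wedge x^c)=\tfrac23e^{123}+2(e^a\wedge f^{bc}-e^b\wedge f^{ca}-e^c\wedge f^{ab}).$$
Therefore
$$X_1^2\Omega_*=e^0\wedge(16m_1+4m_2+4m_3)=16e^0\wedge(e^{123}+e^1\wedge f^{23}-2e^2\wedge f^{31}-2e^3\wedge f^{12}).$$
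Its inner products with
$$\omega_1^2-\omega_2^2\in N_5\qquad\text{and}\qquad2e^{0123}+2f^{0123}-\sum\sigma_a\wedge\sigma_a'\in N_{14}$$
are 96 and 80.

By (F1), the $K$-orbit of the normal component of $X_1^2\Omega_*$ spans the normal space and has mean zero. So zero is an interior point of its convex hull. Choose $k_1,\dots,k_m\in K$ such that the normal components of the $k_jX_1^2\Omega_*$ span the normal space and satisfy a linear relation with all coefficients positive.

Put $\xi_j=k_je^0$. For $\Omega$ near $\Omega_*$, choose $u_j(\Omega)\in k_jP$ smoothly, with $u_j(\Omega)\Omega_*=\Omega$ and $u_j(\Omega_*)=k_j$. Then $Y_j=u_jX_1u_j^{-1}$ satisfies (a) and (b).

For $\Omega$ near $\Omega_*$, the map
$$\mathbb R^m\to\Lambda^4V^*/T_\Omega\mathcal O,\qquad (t_j)\mapsto\sum t_jY_j^2\Omega,$$
has a smooth right inverse and a smooth kernel vector with positive entries. Apply the right inverse to $E$, add a large fixed multiple of the kernel vector, and take square roots. This gives the $A_j$. ∎

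## 3. Approximate solutions

**Proposition 4.** *Let $(\Omega_p,a_p)\in\mathcal Q\times\mathcal P$ be a family over $D$. Suppose that for $p$ near $\partial D$ the form $\Omega_p$ is closed and represents $a_p$. Let $\varepsilon>0$. After a homotopy of $\Omega$ that is fixed near $\partial D$, there is a family of closed forms $\Phi_p\in a_p$ such that*
$$|\Phi_p-\Omega_p|_{\Omega_p}<\varepsilon$$
*everywhere, and $\Phi_p=\Omega_p$ near $\partial D$.*

We use two standard tools.

**Holonomic approximation** [EM, §3.1]. Let $\Sigma\subset M$ be a polyhedron of positive codimension. Let $F_p$ be a family of sections of the 1-jet bundle of a vector bundle, vanishing for $p$ near $\partial D$. Then there are isotopies $h_p^\tau$ of $M$, and sections $\gamma_p$, such that $j^1\gamma_p$ is arbitrarily close to $F_p$ near $h_p^1(\Sigma)$. Near $\partial D$ the isotopies are trivial and $\gamma_p=0$.

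**The loop lemma of convex integration** [G, §2.4]. Let $Z$ be a manifold and $E$ a finite-dimensional vector space. Let $\mathcal R\subset Z\times E$ be open and contain the zero section. Let $v:Z\to E$ have compact support, with $v(z)$ in the convex hull of the component of $0$ in $\mathcal R_z$. Then there is a family of loops in $\mathcal R_z$ with mean $v(z)$, homotopic in $\mathcal R$ to the zero family. The loops and the homotopy can be supported in any neighbourhood of $\operatorname{supp}v$.

We also use the following identity. Let $\xi$ be a constant covector, regarded also as a linear function. Let $\nu(z,\theta)$ be a 3-form with compact support in $z$ that is $2\pi$-periodic with mean zero in $\theta$. Let $\Theta$ be its primitive in $\theta$ with mean zero. Then
$$d\big(\lambda^{-1}\Theta(z,\lambda\xi(z))\big)=\xi\wedge\nu(z,\lambda\xi(z))+\lambda^{-1}(d_z\Theta)(z,\lambda\xi(z)).\tag{4}$$
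Adding this exact form, for large $\lambda$, is called *corrugating by $\xi\wedge\nu$*.

*Proof of Proposition 4.* It suffices to obtain the bound $C\varepsilon$ for small $\varepsilon$. In this proof $C$ denotes universal constants.

**Step 1: reduction to $\mathbb R^8$.** Triangulate $M$. Remove from the 7-skeleton the open 7-simplices crossed by a spanning tree of the dual graph. The remaining polyhedron $\Sigma$ has complement diffeomorphic to $\mathbb R^8$.

Choose closed forms $\Phi^0_p\in a_p$, equal to $\Omega_p$ near $\partial D$. Apply holonomic approximation to formal 1-jets of 3-forms whose formal exterior derivatives are $\Omega_p-\Phi^0_p$. Pull back both $\Omega_p$ and $\Phi^0_p+d\gamma_p$ by $h_p^1$. We now have closed forms $\Phi_p\in a_p$ with $|\Phi-\Omega|_\Omega<\varepsilon$ near $\Sigma$, and $\Phi=\Omega$ near $\partial D$.

Identify $M\setminus\Sigma$ with $V$, preserving orientation. Use linear coordinates $(t,z^1,\dots,z^7)$ with $dt=e^0$, and put $Z=V\times\operatorname{int}D$. Since $Z$ is contractible, we may write $\Omega=u\Omega_*$ with $u:Z\to P$.

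A *modification* of $(\Phi,u)$ adds to $\Phi$ the derivative of a 3-form with compact support in $Z$, and changes $u$ by a compactly supported homotopy in $G$. We seek modifications after which
$$|u^{-1}\Phi-\Omega_*|\le C\varepsilon\quad\text{on }Z.\tag{5}$$

By (F2), whenever $\phi|_H$ is near $\beta$ we can choose $w(\phi)\in P$ with $w(\phi)^{-1}\phi\in\mathcal A$. We take $w$ to be a smooth function of $\phi|_H$, equal to 1 at $\beta$.

Let $\chi$ be a cutoff that equals 1 outside a compact set and is supported where $|u^{-1}\Phi-\Omega_*|<\varepsilon$. Put
$$w_1=w\big(\Omega_*+\chi(u^{-1}\Phi-\Omega_*)\big),$$
and replace $u$ by $uw_1$. At the end of the proof we undo this by multiplying on the right by $w_1^{-1}$. Since $|w_1-1|\le C\varepsilon$, this affects only the constant in (5). We may thus assume that
$$u^{-1}\Phi\in\mathcal A\quad\text{and}\quad|u^{-1}\Phi-\Omega_*|\le C\varepsilon\qquad\text{outside a compact subset of }Z.\tag{6}$$
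Modifications preserve (6).

**Step 2: arranging that $u^{-1}\Phi\in\mathcal A^+$ everywhere, with $u$ still valued in $P$.** There is a positive 8-form $\mu$ such that $\mu-\Phi^2$ has compact support in $Z$ and integral zero for each $p$. To construct it, take a cutoff $\kappa$ on $V$ equal to 1 on a large ball. Since $\int_V\Phi_p^2=a_p^2[M]>0$, we may assume that $\int\kappa\Phi_p^2>0$ for all $p$. Set
$$\mu=(1-\kappa)\Phi^2+c(p)\kappa\,\mathrm{vol},$$
with the appropriate $c(p)>0$, and interpolate with $\Phi^2$ near $\partial D$.

Keep $\mu$ fixed, and define
$$F(T,p)=\int_{t\le T}(\mu-\Phi^2).$$
This function has compact support. By Stokes' theorem, adding $d\gamma$ to $\Phi$ decreases $F$ by
$$\int_{t=T}\gamma\wedge(2\Phi+d\gamma).\tag{7}$$

Choose balls $B_1,B_2\subset H$ with disjoint closures, so far out that (6) holds on neighbourhoods of the cylinders over them. By (F2), there are 2-forms $\rho_i$ along the slices $\{t=T\}$, supported over $B_i$, with
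$$2\int_{t=T}dz^1\wedge\rho_i\wedge\Phi=1$$
for all $T$ and $p$. The form $\gamma=F\,dz^1\wedge\rho_i$ satisfies $\gamma\wedge d\gamma=0$, so adding $d\gamma$ makes $F$ vanish. Do this with $i=1$. The next modifications will be supported in a fixed compact set that avoids the cylinder over $B_2$.

Put $b=u\beta$, a map $Z\to\mathcal S$, and write
$$b-\Phi|_H=\sum_{j=1}^7dz^j\wedge\nu_j$$
with compactly supported $\nu_j$. We remove the seven terms in turn.

At the $j$-th step, Lemma 1 and the loop lemma give loops $b(z,\theta)$ in $\mathcal S\cap(b(z)+dz^j\wedge\Lambda^3H^*)$ with mean $b-dz^j\wedge\nu_j$. Corrugate $\Phi$ by the loop minus its mean. By (4), the new form $\Phi'$ satisfies
$$b':=\Phi'|_H+\sum_{i>j}dz^i\wedge\nu_i=b(z,\lambda z^j)+O(\lambda^{-1}).$$
For large $\lambda$, the map $b'$ takes values in $\mathcal S$ and is homotopic to $b$ with compact support. Lift this homotopy through the fibration $P\to\mathcal S$ to modify $u$, and continue with $b'$.

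After seven steps, $\Phi|_H=u\beta$ everywhere. Each corrugation has $\gamma=O(\lambda^{-1})$ and $d\gamma=O(1)$. By (7), choosing the frequencies successively large makes $F$ as small as we wish.

Now make $F$ vanish again, using $\rho_2$. The restriction $\Phi|_H$ changes by $F\,d_H(dz^1\wedge\rho_2)$, where $d_H$ is the exterior derivative along the slices. This involves no derivative of $F$, and it takes place in a fixed compact set where $\Phi$ has not yet been altered. So $\Phi|_H$ stays in $\mathcal S$, and a small modification of $u$ restores $\Phi|_H=u\beta$.

Since $F=0$, the Poincaré lemma with compact supports and parameters gives $\mu-\Phi^2=dt\wedge d_H\eta$, for a compactly supported 6-form $\eta$ along the slices. By (F2), we can write $\eta=2\rho\wedge\Phi|_H$ with $\rho$ compactly supported. Replace $\Phi$ by $\Phi+dt\wedge d\rho$. Its restriction to the slices is unchanged, and its square is now $\mu$. Thus
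$$\phi:=u^{-1}\Phi\in\mathcal A^+\quad\text{on }Z.$$

**Step 3: reaching the forms $\phi_s$.** By (6), there is a map $E:Z\to e^0\wedge\Lambda^3H^*$ with $|E|\le C\varepsilon$, such that $\phi=\Omega_*+E$ outside a compact set. Choose a compactly supported $\kappa:Z\to[0,1]$ equal to 1 on that set.

By Lemma 2, there is a smooth path $(g(\tau),s(\tau))$ in $\mathcal Y$, for $0\le\tau\le1$, with two properties:

* it equals $(1,0)$ for $\tau\le\frac12$;
* for some $\tau_1,\dots,\tau_l\ge\frac12$, the convex hull of the forms $g(\tau_i)\phi_{s(\tau_i)}$ contains $\phi(\operatorname{supp}\kappa)$.

Choose a cutoff $\chi(\tau)$ with $\chi(0)=1$ and $\chi=0$ for $\tau\ge\frac12$. Put
$$\Gamma(z,\tau)=g(\tau)\big(\phi_{s(\tau)}+\chi(\tau)E(z)\big)\in\mathcal A.$$
There are continuous barycentric weights $v_i$ on $\operatorname{supp}\kappa$ such that, on all of $Z$,
$$\phi=(1-\kappa)\Gamma(\cdot,0)+\sum_i\kappa v_i\,\Gamma(\cdot,\tau_i).$$

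Let $\tau(z,\theta)$ equal $\tau_i$ on consecutive arcs of the circle of relative lengths $\kappa v_i$, and equal zero on the rest. This defines a compactly supported continuous map $Z\to L^1(S^1)$. After mollification, $\tau$ is smooth and compactly supported, and the mean of $\Gamma(z,\tau(z,\cdot))$ is uniformly as close to $\phi(z)$ as we wish.

Because $u$ takes values in $P$, the loop $u\Gamma(z,\tau(z,\cdot))$ minus its mean lies in $dt\wedge\Lambda^3V^*$. Corrugate by it. Replace $u$ by $u\,g(\tau(z,\lambda t))$; scaling $\tau$ to zero shows that this is a modification. With $s=s(\tau(z,\lambda t))$, we obtain
$$|u^{-1}\Phi-\phi_s|\le C\varepsilon.$$

Replace $u$ by $u\,w(u^{-1}\Phi)$, which is a small compactly supported change. Approximate $s$ uniformly by $r^2$, where $r$ is smooth and compactly supported. We now have
$$\phi:=u^{-1}\Phi\in\mathcal A,\qquad|\phi-\phi_{r^2}|\le C\varepsilon.\tag{8}$$
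The map $u$ no longer takes values in $P$, and the 1-form $\xi=ue^0$ need not have integrable kernel.

**Step 4: returning from $\phi_s$ to $\Omega_*$.** For $X\in\{X_1,X_2,X_3\}$ and $a\in\mathbb R$, define an operator on 4-forms by
$$J(aX)=\frac1{2\pi}\int_0^{2\pi}\exp(2a\cos\theta\,X)\,d\theta=1+a^2X^2+O(a^4).$$
Since $X$ is real diagonalizable, $J(aX)$ is invertible. Both it and its inverse preserve $\mathcal A$.

Consider triples $(\Phi,u,\phi)$ with $\phi$ valued in $\mathcal A$ and $ue^0=\xi$. Call $\Phi-u\phi$ the *discrepancy*. Initially it is zero.

Suppose that $a$ is a compactly supported function, and that $|\xi-\zeta|\le\eta$ on its support for some constant covector $\zeta$. Put $\phi'=J(aX)^{-1}\phi$. Then
$$u\exp(2a\cos\theta\,X)\phi'-u\phi=\xi\wedge\nu(z,\theta),$$
where $\nu\in u\Lambda^3H^*$ has mean zero and vanishes where $a=0$.

A *move* corrugates $\Phi$ by $\zeta\wedge\nu$, replaces $u$ by $u\exp(2a\cos(\lambda\zeta)X)$, and replaces $\phi$ by $\phi'$. It is a modification, and it preserves $ue^0=\xi$ because $Xe^0=0$. It changes the discrepancy by
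$$(\zeta-\xi)\wedge\nu+O(\lambda^{-1}).\tag{9}$$

Choose cutoffs $\chi_j$ with $\sum\chi_j^2=1$ on $\operatorname{supp}r$, such that $\xi$ is within $\eta$ of a constant on each support. By the covering dimension of $Z$, we may assume that each point lies in at most $m_0=9+\dim D$ supports. For every $j$ and every $i\in\{1,2,3\}$, perform $n$ moves with $X=X_i$ and $a=\chi_jr/\sqrt n$. The final value of $\phi$ is
$$\prod_{i,j}J(\chi_jrX_i/\sqrt n)^{-n}\phi=\exp(-r^2L)\phi+O(n^{-1}),$$
uniformly in the choice of cutoffs. By (2) and (8), we can fix $n$ so that this is within $C\varepsilon$ of $\Omega_*$.

At most $3nm_0$ moves affect any given point. Hence, on $\operatorname{supp}r$, all the $u$, $u^{-1}$ and $\nu$ that occur are bounded independently of the cutoffs and the frequencies. Choose $\eta$ small, and then choose the frequencies successively large. By (9), the final value of $|u^{-1}\Phi-\phi|$ is less than $\varepsilon$. This proves (5). ∎

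## 4. The elliptic correction

**Lemma 5.** *Fix $k\ge0$ and $0<\alpha<1$. Let $\mathcal B\subset\mathcal Q$ be bounded in $C^{k,\alpha}$, with values in a compact subset of the bundle of quaternionic forms. There are $\eta,B>0$ with the following property.*

*If $\Omega\in\mathcal B$, and $\Phi$ is a smooth closed form with $\|\Phi-\Omega\|_{k,\alpha}\le\eta$, then there is $\mathsf C(\Phi,\Omega)\in\mathcal Q_{\rm cl}$ with*
$$\|\mathsf C(\Phi,\Omega)-\Omega\|_{k,\alpha}\le B\|\Phi-\Omega\|_{k,\alpha}.$$
*The map $\mathsf C$ is continuous in the $C^\infty$ topology, and its value does not depend on $\mathcal B$.*

*Proof.* Superscripts $\pm$ denote self-dual and anti-self-dual parts for the metric of $\Omega$. A self-dual form $\psi$ has a Hodge decomposition $\psi=h+d\gamma+*d\gamma$, with $h$ harmonic and self-dual. Put $T\psi=h+2d\gamma$. Then
$$dT\psi=0,\qquad(T\psi)^+=\psi,\qquad\|T\psi\|_{L^2}\le\sqrt2\,\|\psi\|_{L^2}.$$

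Using a fixed background metric, write any closed form $\Psi$ as $h_0+d\gamma$, with $h_0$ harmonic and $\gamma$ coexact. Both $h_0$ and $\|\gamma\|_{L^2}$ are controlled by $\|\Psi\|_{L^2}$. For a covector $\xi$ and a 3-form $\nu$, the identity $(\xi\wedge\nu)^2=0$ gives
$$|(\xi\wedge\nu)^+|=|(\xi\wedge\nu)^-|.\tag{10}$$
So the operator $\gamma\mapsto((d\gamma)^+,d^*\gamma)$, with $d^*$ taken for the background metric, has uniformly injective symbol. Its coefficients are bounded in $C^{k,\alpha}$. The Schauder estimate gives
$$\|\Psi\|_{k,\alpha}\le B\big(\|\Psi^+\|_{k,\alpha}+\|\Psi\|_{L^2}\big).$$
Thus $T$ is bounded on $C^{k,\alpha}$, uniformly for $\Omega\in\mathcal B$.

By (F1), the forms $\exp(S)\Omega$, with $S$ small, symmetric and trace-free, make up a graph
$$\{\Omega+v+\mathcal G(v):v\in\Lambda^4_-\text{ small}\}.$$
Here $\mathcal G(v)\in\Lambda^4_+$ is smooth in $(\Omega,v)$ and is $O(|v|^2)$. Put $E=\Phi-\Omega$. The closed form $\Phi+T\psi$ lies on this graph if
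$$\psi=\mathcal G\big((E+T\psi)^-\big)-E^+.$$
For small $\eta$, the right side is a contraction on a ball of radius $O(\|E\|_{k,\alpha})$ in $C^{k,\alpha}$. Let $\psi$ be the limit of its iterates starting at zero, and set $\mathsf C(\Phi,\Omega)=\Phi+T\psi$.

For regularity, write $T\psi=h_0+d\gamma$ as above. Then $\gamma\in C^{k+1,\alpha}$ solves the first-order system with smooth data
$$(E+h_0+d\gamma)^+=\mathcal G\big((E+h_0+d\gamma)^-\big),\qquad d^*\gamma=0.$$
We may assume $|D_v\mathcal G|\le\frac12$, so the linearization has injective symbol by (10). Difference quotients and Schauder estimates show that $\gamma$ is smooth, with bounds that are locally uniform in the data. The fixed point depends continuously on the data in $C^{k,\alpha}$. These bounds then give continuity in $C^\infty$. ∎

## 5. The Nash iteration

Given a family $\Omega_0$ in $\mathcal Q$, we measure pointwise norms with its metrics. Let $\Pi$ be the fibrewise nearest-point projection to quaternionic forms. It is smooth on a ball of universal radius about $\Omega_0$. Applying $\Pi$ to line segments shows that quaternionic forms in this ball are homotopic to $\Omega_0$.

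**Proposition 6.** *There are $\delta_*,C>0$, depending only on $\dim D$, with the following property. Let $\Omega_0$ be a family in $\mathcal Q$, and let $\Phi_0$ be a family of closed forms with $|\Phi_0-\Omega_0|\le\delta_*$.*

*Then there are $\alpha,B>0$ such that, for every continuous $\delta_0:D\to(0,\delta_*]$ with $|\Phi_0-\Omega_0|\le\delta_0$, there is a family $\widehat\Omega$ in $\mathcal Q_{\rm cl}$ with*
$$\|\widehat\Omega-\Omega_0\|_{C^0}\le C\delta_0^{1/2},\qquad\|\widehat\Omega-\Omega_0\|_{C^{0,\alpha}}\le B\delta_0^{1/4}.$$
*The classes $[\widehat\Omega]$ can be made uniformly as close to $[\Phi_0]$ as desired.*

*Proof.* Constants denoted by $C$, and those implicit in $O(\cdot)$, depend only on $\dim D$. Constants denoted by $B$ or $B_i$ may also depend on $(\Phi_0,\Omega_0)$, but not on $\delta_0$ or on the stage of the iteration.

Fix a small universal $c>0$. Cover $M\times D$ by finitely many open sets, each lying over a coordinate chart of $M$, on which $\Omega_0$ is within $c$ of $\Omega_*$ in those coordinates. We take $c$ so small that, on these sets, quaternionic forms within $2c$ of $\Omega_0$ lie in $\mathcal V$, and coordinate norms agree with our norms up to a factor 2.

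After refining the cover, each point lies in at most $9+\dim D$ of the sets. Choose subordinate cutoffs $\chi_i$ with $\sum\chi_i^2=1$. This cover remains fixed.

**One stage.** Suppose that $\Phi$ is closed, $\Omega$ is quaternionic, and
$$|\Omega-\Omega_0|\le c,\qquad|\Phi-\Omega|\le\delta\le\delta_*,\qquad1+\|\Phi\|_{C^1}+\|\Omega\|_{C^1}\le R.$$
Here $\delta$ and $R$ are continuous positive functions of $p$. We construct a closed $\Phi'$ cohomologous to $\Phi$, and a quaternionic $\Omega'$, such that
$$|\Omega'-\Omega|\le C\delta^{1/2},\qquad|\Phi'-\Omega'|\le C\delta^{3/2},\qquad1+\|\Phi'\|_{C^1}+\|\Omega'\|_{C^1}\le B\delta^{-B}R.\tag{11}$$

In the $i$-th chart, use Lemma 3 to define
$$a_{ij}=\delta^{1/2}\chi_i\,A_j\big(\Omega,(\Phi-\Omega)/\delta\big).$$
Write $Y_{ij}$ for $Y_j$ in that chart. Then $|a_{ij}|\le C\delta^{1/2}$, and Lemma 3(c) gives
$$v:=\Phi-\Omega-\sum_{i,j}a_{ij}^2\,Y_{ij}(\Omega)^2\Omega\in T_\Omega\mathcal O,\qquad|v|\le C\delta.\tag{12}$$

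We treat the pairs $(i,j)$ one at a time. Let $(\tilde\Phi,\tilde\Omega)$ be the current forms, and let $\tilde R\ge R$ bound their $C^1$ norms. Consider the loop of quaternionic forms
$$\ell(z,\theta)=\exp\big(2a_{ij}\cos\theta\,Y_{ij}(\tilde\Omega)\big)\tilde\Omega.$$
Its mean is
$$\bar\ell=\tilde\Omega+a_{ij}^2\,Y_{ij}(\tilde\Omega)^2\tilde\Omega+O(|a_{ij}|^3).$$
By Lemma 3(b), we have $\ell-\bar\ell=\xi_j\wedge\partial_\theta\Theta$, where $\Theta$ is the mean-zero primitive of $\xi_j^\sharp\lrcorner(\ell-\bar\ell)$. The form $\Theta$ vanishes outside $\operatorname{supp}\chi_i$. The spatial $C^1$ norms of $\ell$, $\Theta$ and $\partial_\theta\Theta$ are at most $B_0\delta^{-1}\tilde R$. The functions $\partial_\theta\ell$ and $\partial_\theta^2\Theta$ are bounded.

Take $\lambda=B_1\delta^{-3}\tilde R$, and let $\Theta_\lambda$ be the spatial mollification of $\Theta$ at scale $\lambda^{-1}$. Replace the current forms by
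$$\tilde\Phi+d\big(\lambda^{-1}\Theta_\lambda(z,\lambda\xi_j(z))\big)\qquad\text{and}\qquad\ell(z,\lambda\xi_j(z)).$$
By (4), the added exact form differs from $\ell-\bar\ell$ by at most $CB_0\delta^2/B_1$. Choose $B_1$ so large that the supports stay in their charts and these errors sum to at most $\delta^2$ over all pairs $(i,j)$.

Mollification gives $|\nabla_z^2\Theta_\lambda|\le C\lambda B_0\delta^{-1}\tilde R$. Hence the new forms have $C^1$ norms at most $B\lambda$. The number of pairs is fixed, so the final $C^1$ norms are at most $B\delta^{-B}R$.

At each point, at most $m(9+\dim D)$ of the amplitudes are nonzero. Thus $\tilde\Omega=\Omega+O(\delta^{1/2})$ throughout, and the loops are defined if $\delta_*$ is small. Each step changes $\tilde\Phi-\tilde\Omega$ by $\tilde\Omega-\bar\ell$, apart from the error just estimated. So at the end, (12) gives
$$\tilde\Phi-\tilde\Omega=v+O(\delta^{3/2}).$$
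The spaces $T_\Omega\mathcal O$ and $T_{\tilde\Omega}\mathcal O$ differ by $O(\delta^{1/2})$, and $|v|=O(\delta)$. Therefore $\tilde\Phi$ is within $O(\delta^{3/2})$ of $\mathcal O$. Taking $\Phi'=\tilde\Phi$ and $\Omega'=\Pi\tilde\Phi$ proves (11).

**Iteration.** Put $\delta_{q+1}=\delta_q^{5/4}$. Choose $\delta_*\le\frac12$ so small that $C\delta_*^{1/4}\le1$ and $\sum_qC\delta_q^{1/2}\le c$. This choice depends only on $\dim D$.

Repeating the stage gives smooth families $(\Phi_q,\Omega_q)$ with $[\Phi_q]=[\Phi_0]$ and
$$|\Phi_q-\Omega_q|\le\delta_q,\qquad|\Omega_{q+1}-\Omega_q|\le C\delta_q^{1/2},\qquad1+\|\Phi_q\|_{C^1}+\|\Omega_q\|_{C^1}\le\delta_q^{-B_2}.$$
The last bound follows by induction, once $B_2$ is large enough that it holds for $q=0$ and that $B\delta^{-B}\le\delta^{-B_2/4}$ for all $\delta\le\frac12$.

Choose $\alpha>0$ with $\frac12(1-\alpha)-\frac54\alpha B_2\ge\frac14$. Interpolation between $C^0$ and $C^1$ gives
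$$\|\Omega_{q+1}-\Omega_q\|_{0,\alpha}+\|\Phi_q-\Omega_q\|_{0,\alpha}\le B\delta_q^{1/4}.$$
Thus $\|\Omega_q-\Omega_0\|_{0,\alpha}\le B\delta_0^{1/4}$, while $\Phi_q-\Omega_q\to0$ in $C^{0,\alpha}$, uniformly in $p$. Apply Lemma 5 with $k=0$ to the set of all the $\Omega_q$. For large $q$, the family $\widehat\Omega=\mathsf C(\Phi_q,\Omega_q)$ has the required properties. ∎

## 6. Proofs of the main results

We shrink $\delta_*$ if necessary, so that the forms given by Proposition 6 lie within $c$ of $\Omega_0$ and in the domain of $\Pi$.

### Part 2 of the theorem

Let $(\Omega_p,a_p)$ be a family in $\mathcal Q\times\mathcal P$ over $D$, with $\Omega_p$ closed and in the class $a_p$ for $p\in\partial D$. We must deform it, relative to $\partial D$, to a family coming from $\mathcal Q_{\rm cl}$.

After reparametrizing $D$, the boundary condition holds near $\partial D$. By Proposition 4, we may assume that there are closed forms $\Phi_p\in a_p$ with $|\Phi-\Omega|\le\delta_*$, and that $\Phi=\Omega$ on a closed collar of $\partial D$. Apply Proposition 6 with
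$$\delta_0(p)=\max\{\delta',\|\Phi_p-\Omega_p\|_{C^0}\},$$
where $\delta'>0$ is small. On the collar, $\|\widehat\Omega-\Omega\|_{0,\alpha}\le B(\delta')^{1/4}$, with $\alpha$ and $B$ independent of $\delta'$.

Let $\tau$ be the collar coordinate, equal to 0 on $\partial D$ and 1 on the inner boundary. The form
$$\Psi=(1-\tau)\Omega+\tau\widehat\Omega$$
is closed. For small $\delta'$, Lemma 5 defines $\mathsf C(\Psi,\Pi\Psi)$ on the collar. This equals $\Omega$ where $\tau=0$ and $\widehat\Omega$ where $\tau=1$. Extend it by $\widehat\Omega$ over the rest of $D$.

The result is a family in $\mathcal Q_{\rm cl}$ that agrees with $\Omega$ on $\partial D$. It is homotopic to $\Omega$ relative to $\partial D$, by means of $\Pi$. Its classes can be made uniformly close to $a_p$, so they are joined to $a_p$ by segments in $\mathcal P$. Since $\dim D$ is arbitrary, part 2 follows. ∎

### Part 1 of the theorem

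Take $\delta_*$ for parameter dimension $b_4(M)$. By Proposition 4, after a homotopy of $\Omega$ there is a closed $\Phi\in a$ with $|\Phi-\Omega|<\delta_*/2$.

Identify $H^4(M;\mathbb R)$ with the harmonic forms of a fixed metric. Let $D$ be a small closed ball of radius $\rho$ about zero in this space. Apply Proposition 6 to the family $(\Phi+b,\Omega)$, $b\in D$. We obtain closed quaternionic forms $\widehat\Omega_b$, homotopic to $\Omega$, with
$$\big|[\widehat\Omega_b]-a-b\big|<\rho/2.\tag{13}$$

We next perturb the whole family so that none of its metrics is Einstein. Choose a chart in which every $\widehat\Omega_b$ takes values in $\mathcal V$. Let $\chi$ be a cutoff supported there and equal to 1 on a ball. Write $\xi=\xi_1$ and $Y=Y_1(\widehat\Omega_b)$. By Lemma 3(b), $Y\widehat\Omega_b=\xi\wedge\nu$ for a family of 3-forms $\nu$. Put
$$r_\lambda=\lambda^{-5/2}\chi\cos(\lambda\xi),\qquad\Omega'_b=\exp(r_\lambda Y)\widehat\Omega_b,\qquad\Phi'_b=\widehat\Omega_b+d\big(\lambda^{-7/2}\chi\sin(\lambda\xi)\,\nu\big).$$
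Uniformly in $b$,
$$\|\Omega'_b-\widehat\Omega_b\|_{2,1/4}=O(\lambda^{-1/4}),\qquad\|\Phi'_b-\Omega'_b\|_{2,1/4}=O(\lambda^{-5/4}).$$

For large $\lambda$, Lemma 5 gives a family $\Omega''_b=\mathsf C(\Phi'_b,\Omega'_b)$ in $\mathcal Q_{\rm cl}$. Its metrics are
$$g_b+r_\lambda h_b+O_{C^2}(\lambda^{-5/4}),$$
where $g_b$ is the metric of $\widehat\Omega_b$ and $h_b=Yg_b$. By Lemma 3(a), $Y$ induces a nonzero, trace-free, real diagonalizable endomorphism of $(\ker\xi)^*$. Hence the restriction $h_b^\top$ of $h_b$ to $\ker\xi$ is nonzero and trace-free.

The linearization of the Ricci tensor is
$$2\operatorname{Ric}'(k)_{ij}=-\nabla^l\nabla_lk_{ij}+\nabla^l\nabla_ik_{lj}+\nabla^l\nabla_jk_{li}-\nabla_i\nabla_j\operatorname{tr}k.$$
Restrict the Ricci tensor of the new metric to $\ker\xi$, and take its trace-free part there. Where $\chi=1$, the result is
$$S_b+\tfrac12\lambda^{-1/2}|\xi|^2\cos(\lambda\xi)\,h_b^\top+O(\lambda^{-5/4}),$$
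where $S_b$ is independent of $\lambda$ and uniformly Lipschitz. Compare two points at distance $O(\lambda^{-1})$ at which the cosine equals $1$ and $-1$. The two values differ by $\lambda^{-1/2}|\xi|^2h_b^\top+O(\lambda^{-1})$, which is nonzero for large $\lambda$. So none of the new metrics is Einstein.

By (13), for large $\lambda$ the continuous map $b\mapsto a+b-[\Omega''_b]$ sends $D$ to itself. By Brouwer's theorem it has a fixed point $b$. Then $\Omega''_b$ represents $a$, is homotopic to $\Omega$, and has a non-Einstein metric. ∎

### The corollary

Part (a) follows from the theorem, since $\mathcal P\ne\emptyset$ exactly when $b_4^+>0$. It applies to $\mathbb HP^2$ and $Gr_2(\mathbb C^4)$ because they are quaternion-Kähler.

A closed connected stably parallelizable 8-manifold of Euler characteristic zero is parallelizable [BK], and so admits a quaternionic form. Hence (a) applies to the connected sum of $k$ copies of $S^4\times S^4$ and $k+1$ copies of $S^3\times S^5$, for every $k\ge1$. These manifolds are 2-connected, which proves (b).

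For (c), embed a finite presentation complex of the group in $\mathbb R^9$, and take the boundary of a smooth regular neighbourhood. This manifold is stably parallelizable, has the given fundamental group, and has even Euler characteristic. Connected sums with copies of $S^4\times S^4$ and $S^3\times S^5$ make $b_4^+$ positive and the Euler characteristic zero. Now apply (a).

For (d), lift the homotopy given by the theorem through the fibration $G/SO(4)_{\rm ir}\to G/K$. Its fibre is the space of cubic discriminants of [HM]. ∎
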